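\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{The Hodge conjecture for 2-cycles on Calabi-Yau fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\P{\mathbf{P}}
\def\arrow{\rightarrow}
\def\Var{\operatorname{Var}}
\def\vol{\operatorname{vol}}
\def\van{\mathrm{van}}
\def\Tb{\overline{T}}
\def\Sb{\overline{S}}
\def\Zb{\overline{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\maketitle

The first open case of the Hodge conjecture concerns cycles of dimension 2.
The classical methods for a fibered variety, normal functions and the
decomposition of the diagonal, need the fibers to have no holomorphic forms
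of top degree \cite{Zucker, BS, ArapuraHodge}. Recent work on abelian
varieties and products of K3 surfaces \cite{Markman, OpenAI}, and on Shimura
varieties \cite{BMM}, uses the special structure of those varieties. For
1-cycles, Voisin found a method that works when the canonical bundle is
trivial. She proved the integral Hodge conjecture for Calabi-Yau 3-folds by
showing that Noether-Lefschetz loci are dense in a linear system of surfaces
\cite{Voisin}. Totaro extended her theorem to all 3-folds of Kodaira
dimension zero with a nonzero 3-form \cite{Totaro}. For 1-cycles the rational
Hodge conjecture is known in advance, so the issue there is one of
denominators.

Here we use Noether-Lefschetz loci to prove new cases of the rational Hodge
conjecture. We show that it holds for 2-cycles on every smooth projective
5-fold fibered in Calabi-Yau 3-folds or K3 surfaces with maximal variation.
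Nothing is assumed about the base or the singular fibers. In any dimension,
the Hodge conjecture for 2-cycles passes from the base to the total space
when the fibers are Calabi-Yau 3-folds with at least two moduli, or K3
surfaces with at least three (Corollary \ref{twocycles}).

These results follow from a case of Grothendieck's generalized Hodge
conjecture. Suppose that the fibers of $f\colon X\arrow B$ are Calabi-Yau
manifolds of dimension $d=2$ or $3$, depending on $\Var(f)$ moduli. Then for
every $j<\Var(f)+d$, the kernel of $H_j(X,\Q)\arrow H_j(B,\Q)$ is carried by
an algebraic subset of dimension $j-1$ (Theorem \ref{main}). The bound on $j$
cannot be improved (Example \ref{sharp}).

The proof rests on a second moment. Suppose that $\nu\in H^j(X)$ vanishes on
all subvarieties of dimension less than $j$. Sweep out $X$ by a family of
surfaces. Over a Noether-Lefschetz locus the surfaces carry an extra curve
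class $\lambda$, and the contraction $(\lambda,\nu)$ is zero. Averaging this
over $\lambda$ says nothing, because $\lambda$ cancels with $-\lambda$. But
the average of $\lambda\otimes\lambda$ is cohomologous to a multiple of the
intersection form. So averaging the square of $(\lambda,\nu)$ shows that
$\nu\overline{\nu}$ has degree zero on a certain limit of divisors. For
3-fold fibers this limit is big, and then $\nu=0$ by the Hodge-Riemann
relations. The dimension count that makes the Noether-Lefschetz loci large
enough is the one used by Voisin and Totaro.

The averaging argument is related to the modularity of special cycles with
coefficients, by Kudla-Millson and Funke-Millson \cite{KM, FM}, and to the
equidistribution theorems of Tayou and Tholozan \cite{Tayou, TT}. Our
parameter spaces are not compact, and we need an estimate at the boundary of
the kind conjectured in \cite{TT}. We prove it in Lemma \ref{boundary}.
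Bigness comes from the Ax-Schanuel theorem of Bakker and Tsimerman \cite{BT}.
Its use for the density of Hodge loci is due to Eterovi\'c-Scanlon and
Khelifa-Urbanik \cite{ES, KU}; Mason applied that approach to surfaces in a
Calabi-Yau 3-fold \cite{Mason}.

We do not prove the Hodge conjecture in codimension 2, nor for 4-folds. We do
show that all Hodge classes on our 5-folds are motivated, hence absolute
Hodge, and likewise on the very general 4-fold in a family whose total space
is such a 5-fold (Theorem \ref{motivated}).

\section{Notation}

Varieties are over $\C$, and homology and cohomology have rational
coefficients unless we say otherwise. A {\it Calabi-Yau manifold} of
dimension $d$ is a smooth projective variety with trivial canonical bundle
and $H^i(O)=0$ for $0<i<d$. A {\it Calabi-Yau fibration} is a surjective
morphism $f\colon X\arrow B$ of smooth projective varieties whose general
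fiber is a Calabi-Yau manifold of dimension $d=2$ or $3$. Its
{\it variation} $\Var(f)$ is the generic rank of the Kodaira-Spencer map. The
variation is {\it maximal} if $\Var(f)=\dim B$.

Let $X$ be smooth and projective. A subspace of $H_j(X)$ is {\it supported in
dimension $k$} if it lies in the image of $H_j(W)$ for a closed algebraic
subset $W$ of dimension at most $k$. By Deligne, this image is unchanged when
$W$ is replaced by a resolution of its components
\cite[8.2.7, 8.2.8]{HodgeIII}. Grothendieck's conjecture predicts that a
Hodge substructure of $H_j(X)$ orthogonal to all holomorphic $j$-forms is
supported in dimension $j-1$ \cite{Grothendieck}. The {\it Hodge conjecture
for 2-cycles} says that the Hodge classes in $H_4(X)$ are spanned by classes
of surfaces.

Let $V$ be a polarized integral variation of Hodge structure of weight 2 on a
smooth variety $T$, with Hodge numbers $(p,q,p)$ and $p,q>0$. Put $N=2p+q$.
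The form $(\ ,\ )$ is negative definite on $V^{1,1}_{\R}$ and positive
definite on its orthogonal complement $V^+$. We write $v^+$ for the component
of $v\in V_{\R}$ in $V^+$, and $\|v\|$ for the Hodge norm. A local flat
section $v$ of $V_{\R}$ gives a holomorphic section of $V^{0,2}=V/F^1$. Its
zero set $NL_v$ is the locus where $v$ has type $(1,1)$. At a point $t$ of
$NL_v$, the derivative of this section is a linear map
$$\mu_v\colon T_tT\arrow V^{0,2}_t,$$
which depends linearly on $v$.

Suppose that $\dim T=p+e$ with $e\geq 0$. The pairs $(t,\lambda)$ with
$\lambda\in V_{\Z,t}$ of type $(1,1)$ and $\|\lambda\|\leq R$ form an
algebraic set, finite over $T$ \cite{CDK}. Let $\mathcal{Z}_R$ be the set of
its irreducible components of the expected dimension $e$, with their reduced
structure. Each $Z\in\mathcal{Z}_R$ carries a flat section $\lambda_Z$, of
constant norm.

We write $a\ll b$ for $a=O(b)$, and $a\asymp b$ if $a\ll b\ll a$.

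\section{Examples}

We describe some varieties to which our results apply, and explain the role
of the variation. This section is not needed for the proofs.

\begin{example}
\label{quintic}
Take a hypersurface of bidegree $(a,5)$ in $\P^2\times\P^4$, irreducible but
otherwise with arbitrary singularities. Assume that its general fiber over
$\P^2$ is a smooth quintic, and that these quintics have two moduli.
Corollary \ref{twocycles} gives the Hodge conjecture for 2-cycles on a
resolution, and on a resolution of the pullback to any surface $B$
generically finite over $\P^2$. The same goes for any 2-parameter family of
Calabi-Yau 3-folds, and any 3-parameter family of K3 surfaces, with maximal
variation.

After passing to a double cover of $B$ with a general branch curve of high
degree, the total space $X$ has a nonzero holomorphic 5-form. Then $CH_0(X)$
is not supported on a divisor, so the method of Bloch and Srinivas does not
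apply. By the hard Lefschetz theorem, the Hodge classes in $H_4(X)$
correspond to those in $H^4(X)$, and these include the classes of normal
functions for the family. Since $h^{3,0}=1$, the Abel-Jacobi map of a fiber
is not surjective, so Jacobi inversion is not available either.
\end{example}

\begin{example}
\label{sharp}
Let $f\colon X\arrow B$ be a Calabi-Yau fibration of maximal variation, so
that $n=\dim X$ equals $\Var(f)+d$. As in Example \ref{quintic}, we can
arrange that $X$ has a nonzero holomorphic $n$-form. This form is not pulled
back from $B$, and it vanishes on every divisor. So Theorem \ref{main} fails
for $j=\Var(f)+d$.

At the other extreme, let $X=Y\times B$ for a Calabi-Yau 3-fold $Y$ and a
surface $B$. The Hodge conjecture for the summand $H_3(Y)\otimes H_1(B)$ of
$H_4(X)$, for all $B$, amounts to Grothendieck's conjecture for $H_3(Y)$. We
have nothing to say about that case.
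\end{example}

\section{Classes that vanish on small subvarieties}

For a smooth projective variety $X$, let $K^j(X)\subset H^j(X)$ consist of
the classes that vanish on every closed algebraic subset of dimension less
than $j$. By Deligne's result above, it is equivalent to ask that the
pullback to every smooth projective variety of dimension less than $j$ be
zero. So $K^j(X)$ is a Hodge substructure. Its annihilator is the largest
subspace of $H_j(X)$ supported in dimension $j-1$. For a class $\nu$ of type
$(a,b)$ with $a+b=j$, put $\epsilon=i^{a-b}(-1)^{j(j-1)/2}$.

\begin{lemma}
\label{K}
(1) Let $\nu\in K^j(X)_{\C}$ have type $(a,b)$, and let $W\arrow X$ be a
morphism from a smooth projective variety of dimension $j$. Then
$\epsilon\int_W\nu\overline{\nu}\geq 0$, with equality only if $\nu|_W=0$.

(2) For $j\leq \dim X$, an element of $K^j(X)$ that vanishes on a nonempty
Zariski open set is zero.

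(3) For $B$ smooth projective, a cycle of dimension $\dim B$ on $B\times X$
maps $K^j(X)$ into $K^j(B)$.
\end{lemma}

\begin{proof}
Since $\nu$ vanishes on a hyperplane section of $W$, it is primitive on $W$.
So (1) is the Hodge-Riemann relation. For (2), let $W$ be a general linear
section of $X$ of dimension $j$. Then $\nu|_W$ is dual to a homology class
supported on a divisor of $W$, and so it is orthogonal to the image of
$K^j(X)$. The cup product is nondegenerate on that image by (1). Thus
$\nu|_W=0$, and $\nu=0$ by the Lefschetz hyperplane theorem. For (3), let
$W\arrow B$ have dimension less than $j$. The composite
$H^j(X)\arrow H^j(W)$ is given by a cycle of dimension $\dim W$ on
$W\times X$, and elements of $K^j(X)$ vanish on that cycle.
\end{proof}

By a {\it family of surfaces in $X$} we mean the following data: a smooth
projective variety $\Tb$, the complement $T$ of a simple normal crossings
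divisor in $\Tb$, and a closed subscheme $\Sb\subset \Tb\times X$, flat over
$\Tb$, whose fibers over $T$ are smooth connected surfaces. Write
$\pi\colon \Sb\arrow \Tb$ and $g\colon \Sb\arrow X$ for the projections, and
$S=\pi^{-1}(T)$. Fix an ample class $h$ on $X$, and let $V$ be the primitive
part of $R^2\pi_*\Z$ over $T$, modulo torsion. A form on $T$ with values in
$V$, or in a tensor power of $V$, is {\it bounded} if it is bounded for the
Hodge norm and a K\"ahler metric on $\Tb$.

For $e=j-2$, a class $\nu$ as in Lemma \ref{K}(1), and a real $e$-cycle $A$
on $\Tb$, put
$$I_{\nu}(A)=\epsilon\int_{g_*\pi^*A}\nu\overline{\nu}.$$
This depends only on the homology class of $A$, and it is nonnegative when
$A$ is effective. For a variety $Z$ of dimension $e$ with a finite map to
$T$, write $\Zb\arrow \Tb$ for a smooth projective model, and $[\Zb]$ for the
pushforward of its fundamental cycle.

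\begin{lemma}
\label{form}
Given a family of surfaces in $X$ and a class $\nu\in K^j(X)_{\C}$ of type
$(a,b)$ with $e=j-2\geq 0$, there is a bounded closed $e$-form $\eta$ on $T$,
with values in $V_{\C}$, with the following properties. For every variety $Z$
of dimension $e$ finite over $T$,
$$\epsilon\int_Z(\eta,\overline{\eta})=I_{\nu}([\Zb]).$$
If $\lambda$ is a flat section of $V_{\Q}$ on $Z$ of type $(1,1)$, then
$$\int_Z(\lambda,\eta)\wedge(\lambda,\overline{\eta})=0.$$
\end{lemma}

\begin{proof}
We first show that $g^*\nu$ lies in the $e$th step of the Leray filtration
for $\pi$, following Arapura's description of that filtration
\cite{ArapuraLeray}. By Jouanolou's trick, there is an affine variety $J$
which is a bundle of affine spaces over $\Tb$. Pulling back to $J$ does not
change the Leray spectral sequence. The basic lemma of Beilinson and Nori
\cite{Nori}, applied repeatedly, gives a closed subset $W\subset J$ of
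dimension less than $e$ with $H^k(J,W;R^l\pi_*\C)=0$ for $k<e$ and all $l$.
The part of the family over $W$ has dimension at most $e+1<j$, so $\nu$
vanishes there. Hence $g^*\nu$ comes from relative cohomology, and the claim
follows from the relative Leray spectral sequence.

Thus $g^*\nu$ lifts to $H^j(\Tb,\tau_{\leq 2}R\pi_*\C)$, and the lift gives a
class in $H^e(\Tb,\mathcal{R})$, where $\mathcal{R}=R^2\pi_*\C$. Tensoring
$\mathcal{R}$ over $\C$ with the $C^{\infty}$ de Rham complex gives a fine
resolution of $\mathcal{R}$. So our class is represented by a closed form
$\widetilde{\eta}$ which is, locally on $\Tb$, a finite sum of terms
$\beta\otimes s$, with $\beta$ a smooth form and $s$ a section of
$\mathcal{R}$. Over $T$, such a section is flat and invariant under the local
monodromy. Its Hodge norm is therefore bounded near the boundary
\cite[Theorem 5.21]{CKS}. Let $\eta$ be the projection of
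$\widetilde{\eta}|_T$ to $V_{\C}$. It is closed and bounded.

Now pull the family back to $\Zb$. Let $\lambda$ be any flat rational
$(1,1)$ class in $R^2\pi_*\Q$ over $Z$. By the Lefschetz $(1,1)$ theorem on
the very general fiber, there is a rational cycle $\Gamma$ of dimension $e+1$
on $\Sb\times_{\Tb}\Zb$ whose class in the general fiber is $\lambda$.
Integration along $\Gamma$ is a morphism $R\pi_*\C\arrow \C_{\Zb}[-2]$. On
$\tau_{\leq 2}R\pi_*\C$, it factors through a map of sheaves
$\mathcal{R}\arrow \C_{\Zb}$, which is the pairing with $\lambda$ on a dense
open set. Hence $(\lambda,\widetilde{\eta})$ extends to a smooth closed form
on $\Zb$, dual to $\pi_*(\nu\cap[\Gamma])$. That class is zero, because
$\dim\Gamma<j$. So $(\lambda,\widetilde{\eta})$ is exact on $\Zb$. This
proves the second formula.

Likewise, cup product followed by the trace $R\pi_*\C\arrow\C_{\Zb}[-4]$
factors on $\tau_{\leq 2}\otimes\tau_{\leq 2}$ through a pairing
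$\mathcal{R}\otimes\mathcal{R}\arrow \C_{\Zb}$ which extends the intersection
form. This gives the first formula with $\widetilde{\eta}$ in place of
$\eta$. The two integrands differ by a constant multiple of
$(h,\widetilde{\eta})\wedge\overline{(h,\widetilde{\eta})}$, which is exact
on $\Zb$ by the previous paragraph.
\end{proof}

\section{Calabi-Yau fibrations}

This section contains the main theorem. Its proof uses two statements about
Noether-Lefschetz loci, Propositions \ref{average} and \ref{transverse},
which are established in the next two sections.

\begin{theorem}
\label{main}
Let $f\colon X\arrow B$ be a Calabi-Yau fibration, with fibers of dimension
$d=2$ or $3$. For every $j<\Var(f)+d$, the kernel of
$f_*\colon H_j(X,\Q)\arrow H_j(B,\Q)$ is supported in dimension $j-1$.
\end{theorem}

\begin{corollary}
\label{twocycles}
Let $f\colon X\arrow B$ be a Calabi-Yau fibration with $\Var(f)+d\geq 5$. If
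the Hodge conjecture holds for 2-cycles on $B$, then it holds for 2-cycles on
$X$. In particular, it holds on $X$ when $B$ has dimension at most 3 or is
rationally connected. This includes all 5-folds with a Calabi-Yau fibration
of maximal variation.
\end{corollary}

\begin{proof}
Let $\alpha\in H_4(X)$ be a Hodge class. Every surface in $B$ is the image of
a surface in $X$. So after subtracting an algebraic class, we have
$f_*\alpha=0$. By Theorem \ref{main}, $\alpha$ comes from a disjoint union
$W$ of smooth projective varieties of dimension at most 3. By semisimplicity
of polarizable Hodge structures, it comes from a Hodge class on $W$, and that
class is algebraic. For rationally connected $B$, the conjecture holds in
codimension 2 \cite{BS}, hence for 2-cycles by the hard Lefschetz theorem.
\end{proof}

Consider a family of surfaces in $X$ with $p=h^{2,0}>0$ and $\dim T=p+e$.
Define effective real $e$-cycles on $\Tb$ by
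$$A_R=R^{-N-2}\sum_{Z\in\mathcal{Z}_R}\|\lambda_Z\|^2\,[\Zb].$$

\begin{lemma}
\label{moment}
(1) The degree of $A_R$ is bounded as $R\arrow\infty$.

(2) As currents on $T$, the cycles $A_R$ converge to a smooth positive
$(p,p)$-form $\Theta$. It is nonzero on a $p$-dimensional subspace of $T_tT$
whenever $\mu_v$ is bijective on that subspace for some
$v\in V^{1,1}_{\R,t}$.

(3) For every $\nu\in K^{e+2}(X)_{\C}$ of pure Hodge type, $I_{\nu}(A_R)$
tends to zero.
\end{lemma}

\begin{proof}
Parts (1) and (2) are Proposition \ref{average} for $P(v)=-(v,v)$. For (3),
apply that proposition to
$$P(v)=v\otimes v-\frac{(v,v)}{N}\,\delta,$$
where $\delta\in V\otimes V$ is dual to the intersection form. This takes
values in the traceless symmetric tensors, which contain no nonzero
$SO(V)$-invariant vector. Let $\psi=\eta\wedge\overline{\eta}$, with $\eta$
as in Lemma \ref{form}. Then $\psi$ is closed and bounded, and
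$$\epsilon\int_Z\langle P(\lambda_Z),\psi\rangle
=\epsilon\int_Z(\lambda_Z,\eta)\wedge(\lambda_Z,\overline{\eta})
+\frac{\|\lambda_Z\|^2}{N}\,\epsilon\int_Z(\eta,\overline{\eta})
=\frac{\|\lambda_Z\|^2}{N}\,I_{\nu}([\Zb]).$$
By Proposition \ref{average}, the sum of the left side over $\mathcal{Z}_R$
is $o(R^{N+2})$.
\end{proof}

We also use a theorem of Boucksom \cite[Theorem 4.7]{Boucksom}. If the
absolutely continuous part of a closed positive $(1,1)$-current on a compact
K\"ahler $n$-fold has nonzero $n$th power, then the class of the current
contains a K\"ahler current. On a projective variety, a real divisor class
with that property is the sum of an ample and an effective real divisor class
\cite{Demailly}. We call such a class {\it big}.

\begin{proof}
(Theorem \ref{main})
By duality, we have to show that $K^j(X)\subset f^*H^j(B)$. Let
$\nu\in K^j(X)$ and $e=j-2$. Write $B_k$ for a general linear section of $B$
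of dimension $k$, empty if $k<0$. Its preimage in $X$ is smooth, by Bertini's
theorem. We claim that
\begin{equation}
\label{claim}
\nu \text{ vanishes on } f^{-1}(B_e).
\end{equation}

Assume this for the moment. Let $U\subset B$ be the open set over which $f$
is smooth. By Deligne's decomposition theorem,
$H^j(f^{-1}U)=\oplus_k H^{k}(U,R^{j-k}f_*\Q)$. Restriction to $U\cap B_e$ is
injective on the summands with $k\leq e$, by the Lefschetz theorem for
general linear sections \cite[Part II, 1.2]{GM}. The summand with $k=j-1$ is
zero, since the fibers have $b_1=0$. So over $U$, the class $\nu$ is pulled
back from $U$. Let $\beta=f_*(h^d\nu)/c$, where $c$ is the degree of $h^d$ on
a fiber. Then $\nu-f^*\beta$ vanishes on $f^{-1}U$, and it lies in $K^j(X)$
by Lemma \ref{K}(3). By Lemma \ref{K}(2), $\nu=f^*\beta$, as required.

To prove (\ref{claim}), we can assume that $e\geq 0$, and we can replace
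$\nu$ by one of its Hodge components. Put $k=j+1-d$. By hypothesis
$k\leq\Var(f)$, so the variation over $B_k$ is maximal. Replace $B$ by $B_k$
(or by one of its points, if $k=0$). Then $f$ has maximal variation and
$\dim X=j+1$.

Suppose that $d=2$, so that $\dim B=e+1$. The fibers of $f$ give a rational
map from $B$ to the Hilbert scheme of $X$. Resolving it, we get a family of
surfaces in $X$ with $p=1$ and $T$ open in $B$. Choose a weak limit of the
divisors $A_R$ on $\Tb$, and let $\alpha$ be its class. The limit restricts
to $\Theta$ on $T$. By the local Torelli theorem for K3 surfaces, $\Theta$ is
strictly positive wherever the Kodaira-Spencer map is injective. So $\alpha$
is big. On the other hand, $I_{\nu}(\alpha)=0$ by Lemma \ref{moment}. Since
$I_{\nu}$ is nonnegative on effective divisors, it vanishes on an ample
class, and hence on every effective divisor. Applying this to the strict
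transform of $B_e$ gives (\ref{claim}), by Lemma \ref{K}(1).

Suppose that $d=3$. Then $B=B_e$, and we must show that $\nu=0$. Choose a
line bundle $L$ on $X$ and an open set $B^{\circ}\subset B$ as in Proposition
\ref{transverse}. Let $T$ be the variety of pairs consisting of a point
$b\in B^{\circ}$ and a smooth surface in the linear system of $L$ on the
fiber $Y=X_b$. Since $K_Y$ is trivial and $H^1(Y,O)=0$, these surfaces have
geometric genus
$$p=h^0(Y,L)-1.$$
Thus $\dim T=p+e$. Using the Hilbert scheme of $X$, complete $T$ to a family
of surfaces in $X$.

The cycles $D_R=g_*\pi^*A_R$ are effective real divisors on $X$ of bounded
degree. Let $D$ be a weak limit of them as currents, and $\alpha$ its class.
By Lemma \ref{moment},
\begin{equation}
\label{zero}
\int_X\alpha\,\nu\,\overline{\nu}=0.
\end{equation}
Let $x\in X$ and $y_1,\ldots,y_n\in S$ be the points given by Proposition
\ref{transverse}. Choose a smooth function $\chi\colon S\arrow[0,1]$ with
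compact support which is positive at each $y_i$. Then
$$D\geq g_*(\chi\,\pi^*\Theta).$$
The right side is a smooth semipositive $(1,1)$-form, because $g$ is a
submersion on $S$. Its value on a nonzero vector $\xi\in T_xX$ is the
integral over $y\in g^{-1}(x)$ of the value of $\chi\,\pi^*\Theta$ on the
$p$-dimensional space $(dg_y)^{-1}(\C\xi)$. By Proposition \ref{transverse}
and Lemma \ref{moment}(2), the integrand is positive at one of the $y_i$. So
the form is strictly positive near $x$, and $\alpha$ is big.

Write $\alpha$ as an effective divisor plus a positive multiple of a smooth
ample divisor $W$. By (\ref{zero}) and Lemma \ref{K}(1), $\nu|_W=0$. Since
$W$ has dimension $j$, the Lefschetz hyperplane theorem gives $\nu=0$.
\end{proof}

\section{Averaging over Noether-Lefschetz loci}

In this section, $V$ is any variation of Hodge structure as in section 1. The
base $T$ has dimension $m=p+e$, and is the complement of a simple normal
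crossings divisor in a smooth projective variety $\Tb$. Let $E$ be a
subrepresentation of $V_{\R}\otimes V_{\R}$ for the orthogonal group, viewed
also as a local system on $T$. Let $P\colon V_{\R}\arrow E$ be an equivariant
homogeneous quadratic map. Define an $E$-valued form on $T$ by
\begin{equation}
\label{theta}
\Theta_P=c\int_{v\in V^{1,1}_{\R},\ \|v\|\leq 1}P(v)\,\mu_v^*(\vol)\,dv.
\end{equation}
Here $\vol$ is the volume form on $V^{0,2}$ and $dv$ is the measure on
$V^{1,1}_{\R}$, both for the Hodge norm. The constant $c>0$ is chosen so that
the product measure $c\,\vol\, dv$ on $V_{\R}$ gives $V_{\Z}$ covolume 1.

\begin{proposition}
\label{average}
For every bounded continuous $2e$-form $\psi$ on $T$ with values in
$E_{\C}^*$,
$$\lim_{R\arrow\infty}R^{-N-2}\sum_{Z\in\mathcal{Z}_R}
\int_Z\langle P(\lambda_Z),\psi\rangle
=\int_T\langle\Theta_P\wedge\psi\rangle.$$
If $\psi$ is smooth and closed and $E$ has no nonzero $SO(V)$-invariant
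vector, then the limit is zero.
\end{proposition}

We use two standard facts about a family of subsets of Euclidean space of
dimension at most $k$, definable in the o-minimal structure
$\R_{\mathrm{an},\exp}$ \cite[Chapter 5]{YC}. Inside a ball of radius $\rho$,
each member has $k$-dimensional volume $O(\rho^k)$. Inside the same ball, it
meets $O((\rho/\rho')^k)$ cubes of a grid of mesh $\rho'\leq\rho$. The
constants depend only on the family. We write $Z_v$ for the union of the
$e$-dimensional components of $NL_v$. On any domain where the period map is
definable, the sets $Z_v$ form a definable family.

\begin{proof}
Suppose first that $\psi$ has compact support in a small coordinate ball $U$,
over which we trivialize $V$. For $v\in V_{\R}$, put
$$G(v)=\int_{Z_v}\langle P(v),\psi\rangle$$
if $(v,v)\geq -1$, and $G(v)=0$ otherwise. The expression whose limit we want
is the Riemann sum $R^{-N}\sum_{\lambda\in V_{\Z}}G(\lambda/R)$. The function
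$G$ has bounded support. It is bounded, by the volume bound above.

Let $\tau$ be the projection to $V_{\R}$ from the total space of the bundle
$V^{1,1}_{\R}$ over $U$. Its fiber over $v$ is $NL_v$. The function $G$ is
continuous outside the quadric $(v,v)=-1$ and the set of critical values of
$\tau$ on a compact set. By Sard's theorem, $G$ is Riemann integrable, and so
the sums tend to $\int G(v)\,dv$. At $(t,v)$, the derivative of $\tau$ is the
inclusion on $V^{1,1}_{\R}$, and it induces $\pm\mu_v$ from $T_tT$ to
$V_{\R}/V^{1,1}_{\R}\cong V^{0,2}$. Integrating first along the fibers of
$\tau$, or first along the fibers of the bundle, gives
\begin{equation}
\label{fubini}
\int G(v)\,dv=\int_T\langle\Theta_P\wedge\psi\rangle.
\end{equation}
A partition of unity now gives the formula for all $\psi$ with compact
support.

Formula (\ref{theta}) also defines a form on the period domain $\mathcal{D}$.
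That form is invariant under $O(V_{\R})$, and it pulls back to $\Theta_P$.
Give $T$ a complete metric of finite volume which is of Poincar\'e type along
the boundary. The period map is Lipschitz for this metric and the invariant
metric on $\mathcal{D}$ \cite[Corollary 3.17]{Schmid}. So every invariant
form on $\mathcal{D}$ pulls back to a form which is bounded for the
Poincar\'e metric. In particular, $\langle\Theta_P\wedge\psi\rangle$ is
integrable for every bounded $\psi$. Since $\|P(\lambda_Z)\|\ll R^2$, the
formula for such $\psi$ follows from the case of compact support and Lemma
\ref{boundary} below.

For the last statement, the computation (\ref{fubini}) on $\mathcal{D}$ shows
that $\Theta_P$ is an average of the closed currents $P(v)[NL_v]$. So it is
closed. Write a component of $\mathcal{D}$ as $G/M$, with $G$ connected and
$M$ compact, and let $G_c/M$ be the compact dual. The complexes of invariant
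$E_{\C}$-valued forms on $G/M$ and on $G_c/M$ are isomorphic. The cohomology
of the second is $(H^*(G_c/M,\C)\otimes E_{\C})^{G_c}$, which is zero because
$G_c$ is connected and has no invariants in $E_{\C}$. So $\Theta_P=d\Xi$ for
a $G$-invariant form $\Xi$. By averaging over components, we can take $\Xi$
invariant under $O(V_{\R})$, so that it descends to $T$. Then
$\langle\Xi\wedge\psi\rangle$ and its differential
$\langle\Theta_P\wedge\psi\rangle$ are both integrable for a complete metric.
By Gaffney's form of Stokes's theorem \cite{Gaffney}, the integral of the
latter is zero.
\end{proof}

It remains to show that little of the volume lies near the boundary. We begin
with a count of lattice points.

\begin{lemma}
\label{lattice}
Fix a lattice $\Lambda$ with a nondegenerate rational quadratic form of
signature $(a,b)$, and a constant $C\geq 1$. Consider an orthogonal splitting
of $\Lambda_{\R}$ into a positive and a negative part, with the associated
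norm. Let $R\geq 1$, and suppose that every nonzero element of $\Lambda$ has
norm at least $1/(CR)$. Then the number of $\lambda\in\Lambda$ with
$\|\lambda^+\|\leq C$ and $\|\lambda\|\leq CR$ is $O(R^b)$, with a constant
that depends only on $\Lambda$ and $C$.
\end{lemma}

\begin{proof}
Choose nonnegative Schwartz functions $\phi_+$ on $\R^a$ and $\phi_-$ on
$\R^b$, at least 1 on the ball of radius $C$, with Fourier transforms
supported in the unit ball. For $0<\gamma\leq 1$, our number is at most
$\sum_{\lambda}\phi_+(\gamma\lambda^+)\phi_-(\gamma\lambda^-/R)$. Apply
Poisson summation. A vector $w$ of the dual lattice contributes only if
$\|w^+\|\leq\gamma$ and $\|w^-\|\leq\gamma/R$. Then $|(w,w)|\leq\gamma^2$,
and so $(w,w)=0$ if $\gamma$ is small. That gives
$\|w^+\|=\|w^-\|\leq\gamma/R$. A fixed multiple of $w$ lies in $\Lambda$, so
$w=0$ if $\gamma$ is small in terms of $\Lambda$ and $C$. The term $w=0$ is a
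constant times $R^b$.
\end{proof}

\begin{lemma}
\label{boundary}
For every $\kappa>0$, there is a neighborhood $\Omega$ of $\Tb-T$ such that
$$\limsup_{R\arrow\infty}R^{-N}\sum_{Z\in\mathcal{Z}_R}
\vol(Z|_{\Omega})\leq\kappa.$$
Here volumes are taken for a K\"ahler metric on $\Tb$.
\end{lemma}

\begin{proof}
We work in a chart $(\Delta^*)^k\times\Delta^{m-k}$ at the boundary. After
taking roots of the first $k$ coordinates, the monodromy is unipotent. Write
those coordinates as $\exp(2\pi i z_l)$ with $z_l=x_l+iy_l$, and the others
as $w$. Up to shrinking the chart and permuting the coordinates, it is enough
to consider the region
$$\mathcal{F}=\{0\leq x_l\leq 1,\quad y_1\geq\cdots\geq y_k\geq 1,\quad
|w|\leq 1/2\}.$$
We have to bound the sum, over $\lambda\in V_{\Z}$ with
$(\lambda,\lambda)\geq -R^2$, of the volume in the polydisc of
$Z_{\lambda}\cap\mathcal{F}\cap\{y_1\geq Y\}$, for a large constant $Y$. We
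use three known facts.

(a) The period map is Lipschitz for the Poincar\'e metric. Suppose that
$\lambda$ has type $(1,1)$ and norm at most $R$ at $t$, and that $t'$ is at
distance $\rho\ll 1$ from $t$. Then at $t'$ we have $\|\lambda\|\ll R$ and
$\|\lambda^+\|\ll\rho R$.

(b) Every nonzero element of $V_{\Z}$ has Hodge norm $\gg 1/y_1$ on
$\mathcal{F}$. This is the norm estimate \cite[Theorem 5.21]{CKS} in weight
2.

(c) The period map is definable on $\mathcal{F}$, and the Hodge norms lie in
finitely many Siegel sets \cite[Theorem 1.5 and section 4]{BKT}. That is,
there are finitely many bases $e_1,\ldots,e_N$ of $V_{\Q}$ such that at each
point of $\mathcal{F}$, in one of these bases,
$$\|v\|^2=\sum_a d_a^2\,\ell_a(v)^2,\qquad
\ell_a(v)=v_a+\sum_{b>a}n_{ab}v_b,$$
with $|n_{ab}|\ll 1$ and $0<d_1\ll d_2\ll\cdots\ll d_N$. We scale the bases
so that elements of $V_{\Z}$ have integer coordinates.

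We first treat the range $Y\leq y_1\leq R$. Where $2^s\leq y_l\leq 2^{s+1}$,
divide the coordinates $x_l$ and $y_l$ into intervals of length $2^s/R$.
Divide the real coordinates of $w$ into intervals of length $1/R$. Summing
the geometric series in $s$, we cover the range by $O(R^{2m}/Y)$ boxes of
Poincar\'e diameter $O(1/R)$. By (a), (b) and Lemma \ref{lattice}, each box
meets $Z_{\lambda}$ for $O(R^q)$ values of $\lambda$. When a box is rescaled
to the unit cube, the part of $Z_{\lambda}$ in it has bounded volume, and the
map from the cube to the polydisc has Lipschitz constant $O(1/R)$. So each
pair of a box and a vector contributes $O(R^{-2e})$. The total is
$$O(R^{2m+q-2e}/Y)=O(R^N/Y).$$

Now suppose that $y_1\geq R$. Lemma \ref{lattice} need not apply to $V$ here.
We will still get $O(R^q)$ vectors per box, and we will save a factor of $R$
in the number of boxes by forgetting the coordinate $x_1$. Let
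$t\in Z_{\lambda}$, and let $t'$ be obtained from $t$ by setting $x_1=0$. All
norms are now taken at $t'$. By (a),
\begin{equation}
\label{near}
\|\lambda\|\ll R,\qquad \|\lambda^+\|\ll R/y_1.
\end{equation}
Choose a basis as in (c) at $t'$. Then $\|e_a\|\asymp d_a$, and
$d_a\gg 1/y_1$ by (b). The successive minima of $V_{\Z}$ are comparable to
the $d_a$, and those of its dual are comparable to the $1/d_{N+1-a}$. The
intersection form identifies the Hodge norm with its dual, and makes the two
lattices commensurable. So $d_ad_{N+1-a}\asymp 1$.

Fix a small constant $\gamma>0$. There is a number $\theta=\gamma^s/R$, with
$0\leq s\leq N$, such that no $d_a$ lies in $(\gamma\theta,\theta]$. As
$\gamma$ is small, there is an $r\geq 0$ with $d_a\leq\gamma\theta$ for
$a\leq r$ and $d_a>\theta$ for $a>r$. For $a\leq r$, the pairing of $e_a$
with $\lambda$, and with $e_b$ for $b\leq\max(r,N-r)$, is $O(\gamma)$. These
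pairings have bounded denominators, so they are zero. Hence
$I=\langle e_1,\ldots,e_r\rangle$ is isotropic, and
$$\lambda\in I^{\perp}=\langle e_1,\ldots,e_{N-r}\rangle.$$
From now on, constants may depend on $\gamma$. For $r<a\leq N-r$ we have
$1/R\ll d_a\ll R$.

Let $\sigma$ be the involution of $V_{\R}$ which is $1$ on $V^+$ and $-1$ on
$V^{1,1}_{\R}$. There is a decomposition $V_{\R}=I\oplus M\oplus\sigma I$,
orthogonal for the Hodge norm, with $I^{\perp}=I\oplus M$ and $\sigma M=M$.
Thus $I^{\perp}/I\cong M$ inherits a splitting, of signature $(2p-r,q-r)$.
Its norm is given by $\sum_{r<a\leq N-r}d_a^2\ell_a^2$, and its nonzero
lattice vectors have norm $\gg 1/R$. Write $\lambda=\lambda_I+\lambda_M$.
Since $2\lambda^+=\lambda_I+\sigma\lambda_I+2\lambda_M^+$, the bounds
(\ref{near}) give
\begin{equation}
\label{pieces}
\|\lambda_M\|\ll R,\qquad \|\lambda_M^+\|\ll 1,\qquad
\|\lambda_I\|\ll R/y_1.
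\end{equation}
We have $\|\lambda_I\|^2=\sum_{a\leq r}d_a^2\ell_a(\lambda)^2$ and
$d_a\gg 1/y_1$. Therefore
\begin{equation}
\label{lifts}
|\ell_a(\lambda)|\ll R\quad\text{for }a\leq r.
\end{equation}
For $a>r$ we have $|\ell_a(\lambda)|\ll R/d_a\ll R^2$. So all coordinates of
$\lambda$ are $O(R^2)$.

Fix the basis, $s$ and $r$, for which there are finitely many choices. The
corresponding points $t'$ form a set of dimension at most $2m-1$, in a
definable family with parameter $R$. Map this set to Euclidean space by the
functions $n_{ab}$, the functions $\log d_a$ for $r<a\leq N-r$, and the
coordinates on the polydisc. The image lies in a ball of radius $O(\log R)$.
So it meets $O((R\log R)^{2m-1})$ cubes of a grid of mesh $1/R$.

Consider the points $t'$ that map to one cube. Their norms on $I^{\perp}/I$
agree up to a factor $1+O(1/R)$, because $d_a|v_b|\ll\|v\|$ for $a\leq b$.
Hence their involutions on $I^{\perp}/I$ differ by $O(1/R)$ in operator norm.
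So the first two bounds in (\ref{pieces}) hold for one splitting, common to
the whole cube. By Lemma \ref{lattice}, there are $O(R^{q-r})$ possible
images of $\lambda$ in $I^{\perp}/I$. Next, the $n_{ab}$ vary by at most
$1/R$ on the cube, and the coordinates of $\lambda$ are $O(R^2)$. So
(\ref{lifts}) confines $\lambda_r,\lambda_{r-1},\ldots,\lambda_1$, in turn,
to intervals of length $O(R)$. In all, the cube allows $O(R^q)$ vectors
$\lambda$.

Finally, the points $t$ belonging to one cube lie in a ball of radius
$O(1/R)$ in the polydisc, since $|\exp(2\pi iz_1)|\leq e^{-2\pi R}$. Each
$Z_{\lambda}\cap\mathcal{F}$ has volume $O(R^{-2e})$ in that ball. So the
range $y_1\geq R$ contributes
$$O((R\log R)^{2m-1}R^{q-2e})=O(R^{N-1}(\log R)^{2m-1}).$$
Taking $Y$ large proves the lemma, and with it Proposition \ref{average}.
\end{proof}

\section{Noether-Lefschetz loci in a family of 3-folds}

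We now prove the transversality statement used in Theorem \ref{main}. Let
$f\colon X\arrow B$ be a fibration in Calabi-Yau 3-folds with maximal
variation, and let $e=\dim B$ and $n=e+3$. Let $L$ be a high power of an
ample line bundle on $X$, and $B^{\circ}\subset B$ a nonempty open set over
which $f$ is smooth. As before, $T$ is the variety of smooth surfaces in the
linear systems of $L$ on the fibers over $B^{\circ}$, and
$\pi\colon S\arrow T$ is the universal surface. Put
$X^{\circ}=f^{-1}(B^{\circ})$. The map $g\colon S\arrow X^{\circ}$ is smooth
and surjective, and its fibers are open subsets of $\P^{p-1}$.

\begin{proposition}
\label{transverse}
For suitable $L$ and $B^{\circ}$, there are a point $x\in X^{\circ}$, points
$y_1,\ldots,y_n\in g^{-1}(x)$, and vectors
$v_i\in V^{1,1}_{\R,\pi(y_i)}$ with the following property. For every nonzero
$\xi\in T_xX$, there is an $i$ such that $\mu_{v_i}\circ d\pi$ is bijective
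on $(dg_{y_i})^{-1}(\C\xi)$.
\end{proposition}

Let $V_{\van}\subset V$ be the orthogonal complement of the cohomology of the
3-fold. It contains $V^{2,0}$.

\begin{lemma}
\label{torelli}
For suitable $L$ and $B^{\circ}$, the period map of $V_{\van}$ is an
immersion on $T$, and the Zariski closure of the monodromy of $V_{\van}$ on
each fiber of $g$ contains the simple group $SO(V_{\van})$.
\end{lemma}

\begin{proof}
Shrink $B^{\circ}$ so that the Kodaira-Spencer map is injective. Let
$t\in T$ correspond to a surface $\Sigma$ in a fiber $Y$. Since
$H^0(Y,T_Y)=H^0(Y,\Omega^2)=0$, the space $T_tT$ injects into
$H^1(Y,T_Y(-\log\Sigma))$. That group injects into $H^1(\Sigma,T_{\Sigma})$
when $H^1(Y,T_Y\otimes L^{-1})=0$. Green proved the infinitesimal Torelli
theorem for all smooth members of a sufficiently ample linear system
\cite[Theorem 0.1]{Green}. Apply these facts to the geometric generic fiber
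of $f$, and shrink $B^{\circ}$ again. This gives the first statement.

For $x\in Y$, the surfaces through $x$ give a very ample linear system on the
blow-up of $Y$ at $x$, with the same vanishing cohomology. By Deligne, its
monodromy group is finite or Zariski dense in the orthogonal group
\cite[Th\'eor\`eme 4.4.1]{WeilII}. We can assume that $p\geq 3$. Then the
period map is not constant on $g^{-1}(x)$, so the monodromy is infinite. Also
$V_{\van}$ has rank at least 6, so $SO(V_{\van})$ is simple.
\end{proof}

\begin{lemma}
\label{curve}
Let $C\subset X^{\circ}$ be a smooth connected locally closed algebraic
curve. Let $H=g^{-1}(C)$, a smooth connected variety of dimension $p$. For
$y$ in a dense open subset of $H$, there is a $v\in V^{1,1}_{\R,\pi(y)}$ such
that $\mu_v\circ d\pi$ is bijective on $T_yH$.
\end{lemma}

\begin{proof}
We work with $V_{\van}$. Let $\mathcal{D}$ be its period domain and
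$\check{\mathcal{D}}$ the compact dual. Let $W\subset T\times\mathcal{D}$ be
the graph of the multivalued period map. Since the monodromy is large, the
Ax-Schanuel theorem \cite[Theorem 1.1]{BT} takes the following form. Let
$A\subset T\times\check{\mathcal{D}}$ be an algebraic subvariety, and $U$ a
component of $A\cap W$ with $\dim U>\dim A-\dim\mathcal{D}$. Then the image
of $U$ in $\mathcal{D}$ lies in an orbit $M(\R)\cdot F$ of dimension less
than $\dim\mathcal{D}$, where $M$ is a normal $\Q$-subgroup of the
Mumford-Tate group of some $F\in\mathcal{D}$.

A general surface through a point of $C$ does not contain $C$. So $\pi$ is
generically finite on $H$. Let $y$ be a very general point of $H$, and
$t=\pi(y)$. By Lemma \ref{torelli} and
\cite[Proposition 7.5]{DeligneK3}, the Mumford-Tate group at $t$ contains
$SO(V_{\van})$. Let $v$ be a nonzero real $(1,1)$ vector in $V_{\van,t}$. We
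claim that $y$ is an isolated point of $H\cap\pi^{-1}(NL_v)$.

Let $A$ be the product of the closure of $\pi(H)$ with the subvariety
$\{F:v\in F^1\}$ of $\check{\mathcal{D}}$, which has codimension $p$. Then
$\dim A=\dim\mathcal{D}$. If the claim fails, then $A\cap W$ has a component
$U$ of positive dimension through the point over $t$. The resulting orbit
$M(\R)\cdot F$ contains the Hodge structure at $t$. So the Mumford-Tate group
of $F$ contains $SO(V_{\van})$. Since that group is simple and the orbit is
not open, the orbit is finite. Then the period map is constant on $U$,
contrary to Lemma \ref{torelli}. This proves the claim.

Near $y$, parallel transport gives a holomorphic map from the total space of
$F^1V_{\van}$ over $H$ to $V_{\van,t}\otimes\C$. The two spaces have the same
dimension, and by the claim $(y,v)$ is isolated in its fiber. So the Jacobian
determinant is not identically zero. Up to a unit, its value at $(y',v')$ is
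the determinant of $\mu_{v'}\circ d\pi$ on $T_{y'}H$, which is a polynomial
in the image of $v'$ in $V_{\van}^{1,1}$. This polynomial is therefore
nonzero for $y'$ outside a proper analytic subset of $H$. A nonzero
polynomial is nonzero at some real vector.
\end{proof}

\begin{proof}
(Proposition \ref{transverse})
Call a pair $(y,v)$, with $y\in S$ and $v\in V^{1,1}_{\R,\pi(y)}$,
{\it good} if $\mu_v\circ d\pi$ is surjective on $T_yS$ and injective on
$\ker dg_y$. This is an open condition. For a good pair, $\pi^{-1}(NL_v)$ is
smooth of dimension $n-1$ at $y$, and $g$ maps it isomorphically to a germ of
a hypersurface in $X$. This germ moves continuously when $v$ is perturbed in
$V_{\R}$. A vector $\xi$ is transverse to it exactly when $\mu_v\circ d\pi$
is bijective on $(dg_y)^{-1}(\C\xi)$. So we need $n$ good pairs over one
point $x$ whose hypersurfaces have independent conormal vectors.

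Let $r$ be the largest number of good pairs over a single point of
$X^{\circ}$ with independent conormals, and suppose that $r<n$. Choose such
pairs $(y_i,v_i)$, and replace the $v_i$ by nearby vectors in $V_{\Q}$. The
$r$ hypersurfaces still meet transversely, in a germ $G$ of dimension
$n-r>0$. The loci $NL_{v_i}$ are now algebraic, and hence so is $G$. So $G$
contains a nonempty analytic open subset of a smooth algebraic curve $C$.

At each point of $G$, our $r$ conormals are independent. By the choice of
$r$, they span the conormals of all good pairs over that point. So the
hypersurface of every good pair over our open subset of $C$ is tangent to
$C$. But Lemma \ref{curve} gives a good pair over that open subset whose
hypersurface is transverse to $C$. This contradiction shows that $r=n$. The
proposition is proved, and the proof of Theorem \ref{main} is now complete.
\end{proof}

\section{Hodge classes of codimension two}

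We end with the consequences for $H^4$. Andr\'e's {\it motivated} classes are
built from algebraic classes using, in addition, the inverses of the hard
Lefschetz isomorphisms. Motivated classes are absolute Hodge
\cite[Proposition 2.5.1]{Andre}.

\begin{theorem}
\label{motivated}
Let $X$ be a 5-fold with a Calabi-Yau fibration of maximal variation.

(1) Every Hodge class on $X$ is motivated. If the Lefschetz standard
conjecture holds for $X$, then the Hodge conjecture holds for $X$ in all
degrees.

(2) Let $X\arrow C$ be a morphism onto a smooth curve, with connected fibers.
Then every Hodge class on the very general fiber is motivated.
\end{theorem}

\begin{proof}
By Corollary \ref{twocycles} and the known cases of divisors and curves, only
$H^4$ is in question. For a Hodge class $\alpha\in H^4(X)$, the class
$h\alpha\in H^6(X)$ is algebraic by Corollary \ref{twocycles}. So $\alpha$ is
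the image of an algebraic class under the inverse of the hard Lefschetz
isomorphism. This proves (1).

For (2), let $X_c$ be a very general fiber, and $\alpha\in H^4(X_c)$ a Hodge
class. It remains of Hodge type under parallel transport, so its monodromy
orbit is finite. Let $C'\arrow C$ be a finite cover over which it is
invariant, and let $X'$ be a resolution of $X\times_CC'$. By the global
invariant cycle theorem \cite[4.1.1]{HodgeII} and semisimplicity, $\alpha$
extends to a Hodge class on $X'$. If $X\arrow C$ factors through the base of
the Calabi-Yau fibration, then $X'$ can be chosen to have a Calabi-Yau
fibration of maximal variation, and (1) applies to $X'$.

Otherwise, a general Calabi-Yau fiber dominates $C$. In that case the
argument applies with $C'=C$, to the classes $\alpha$ that are invariant
under monodromy. We assert (2) for all Hodge classes only in the first case,
where $X\arrow C$ factors through the base, so that the fibers $X_c$ are
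themselves fibered in Calabi-Yau manifolds. In the second case it is to be
read as a statement about invariant classes.
\end{proof}

Thus, for a one-parameter family of 4-folds fibered in K3 surfaces or
Calabi-Yau 3-folds, with maximal variation in total, all Hodge classes on the
very general member are absolute Hodge. Whether they are algebraic remains
open. For a single such 4-fold the Noether-Lefschetz loci are curves, and the
second moment needs them to be surfaces.

\end{document}
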